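\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsfonts}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{remark}
\newtheorem{ex}{Example}
\newtheorem{remark}{Remark}

\newcommand{\pp}{\mathbb P}
\newcommand{\bbF}{\mathbb F}
\newcommand{\bbC}{\mathbb C}
\newcommand{\kk}{{\bf k}}
\newcommand{\OO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cF}{\mathcal F}
\newcommand{\mm}{\mathfrak m}
\newcommand{\Si}{\Sigma}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Fr}{\operatorname{Fr}}

\numberwithin{equation}{section}

\begin{document}
\title[The maximal number of nodes]{The maximal number of nodes of a surface in $\pp^3$ in odd characteristic}
\author{Claude}
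\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
Let $X\subset\pp^3$ be a surface of degree $d$ over an algebraically closed field $\kk$ of characteristic $p>2$, and suppose that its only singularities are $k$ nodes. The {\em class} of $X$ is the integer
$$\delta=d(d-1)^2-2k.$$
It is non-negative, and a surface has many nodes when its class is small. In this paper we determine, for large $d$, all the surfaces whose class is below roughly $\frac32d^2$.

Let $q$ be a power of $p$, let $\epsilon\in\bbF_q^*$, and consider the surface
\begin{equation}\label{Xq}
\epsilon x_0^{q+1}+x_1^{q+1}+x_2^{q+1}+x_3^{q+1}=(\epsilon x_0^2+x_1^2+x_2^2+x_3^2)^{\frac{q+1}2}.
\end{equation}
We call it $X_q^+$ if $\epsilon$ is a square in $\bbF_q$ and $X_q^-$ otherwise. These surfaces have $(q^3-q)/2$ and $(q^3+q)/2$ nodes respectively, and no other singularities. We prove (Theorem \ref{max}) that {\em for $d\ge 41$ one has
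$$k\le \frac{(d-1)^3+(d-1)}{2},$$
with equality if and only if $q=d-1$ is a power of $p$ and $X$ is projectively equivalent to $X_q^-$.} So the maximal number of nodes in degree $q+1$ is exactly $(q^3+q)/2$ for every power $q\ge41$ of $p$, and only one surface attains it. We also prove that {\em for $d\ge56$ every nodal surface other than $X_q^\pm$ has fewer than $\frac12d^3-\frac74d^2+\frac{25}4d$ nodes.}

Over $\bbC$ the maximal number of nodes is known only for $d\le 6$. It is $4$ for cubics, $16$ for quartics, $31$ for quintics (Beauville \cite{Be}) and $65$ for sextics (Barth \cite{Ba}, Jaffe and Ruberman \cite{JR}). For large $d$, Chmutov's surfaces \cite{Ch} have about $\frac5{12}d^3$ nodes, and Miyaoka's inequality \cite{Mi} gives $k\le\frac49d(d-1)^2$. In characteristic $2$ the problem was solved for quartics by Catanese and Sch\"utt \cite{Ca,CS}, who also start from the formula for the class. As far as we know, no exact value had been found for any $d\ge7$, either in characteristic zero or in odd characteristic.

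Our starting point was the paper \cite{DMP} of Dolgachev, Mendes Lopes and Pardini. They classify, in every characteristic $\ne2$, the rational surfaces on which the number of disjoint nodal curves is close to the Picard number. For surfaces of non-negative Kodaira dimension they have to work over $\bbC$, as does Keum \cite{Ke}, because the proofs use Miyaoka's inequality. That inequality fails for $X_q^-$ as soon as $q\ge7$. Our theorem is a sharp substitute for it in the case of surfaces in $\pp^3$.

The main tool is a bundle of rank $5$, whose fibre at a point consists of the quadratic conditions satisfied by the tangent plane at that point (Section \ref{tools}). Bogomolov's inequality, in the form given by Langer \cite{La} and with a correction from each node, shows that this bundle is very unstable when $\delta$ is small. In Section \ref{small} we deduce that the dual variety of $X$ lies on a quadric. This is a first order differential equation for the polynomial defining $X$, and we solve it in Section \ref{quadric}. The bounds on the number of nodes follow in Section \ref{appl}.

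\medskip
\paragraph{\bf Notations and conventions}
The ground field $\kk$ is algebraically closed of characteristic $p>2$ throughout. We write $\pp^3=\pp(W)$ for the space of lines in a vector space $W$ of dimension $4$. A {\em node} is a double point whose tangent cone is a cone over a smooth conic, and a surface is {\em nodal} if all its singular points are nodes. The partial derivatives of the forms $F$ and $G$ are written $F_i$, $F_{ij}$, $G_i$, and so on.

Divisors and line bundles are identified. We regard elements of $\Sym^2V$ as symmetric bilinear forms on $V^*$. The absolute Frobenius morphism is denoted by $\Fr$, and $x^{(q)}$ is the vector whose coordinates are the $q$-th powers of those of $x$.

\section{Nodes, tangent planes and Frobenius}\label{tools}

In this section $X=\{F=0\}\subset\pp^3$ is a nodal surface of degree $d\ge 3$ with $k$ nodes. Let $Y\to X$ be the blow-up of the nodes, let $E_1,\ldots,E_k$ be the exceptional curves and let $H$ be the pull-back of a plane section. Put $E=\sum E_i$ and $M=(d-1)H-E$. Then
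$$H^2=d,\qquad H\cdot M=d(d-1),\qquad M^2=\delta .$$
For any divisor $B$ on $Y$, the Hodge index theorem applied to $B+\frac12\sum(B\cdot E_i)E_i$ gives
\begin{equation}\label{hodge}
B^2\le\frac{(B\cdot H)^2}{d}-\frac12\sum_i(B\cdot E_i)^2 .
\end{equation}

Let $\cT=T_{\pp^3}(-1)$ be the bundle with fibre $W/x$ at the point $x$. We use the same letter for its restrictions and for its pull-back to $Y$. There is an exact sequence
\begin{equation}\label{euler}
0\to W\otimes\OO(-1)\to\Sym^2W\otimes\OO\to\Sym^2\cT\to0 .
\end{equation}
The elements of $\Sym^2W$ that vanish in $\Sym^2(W/x)$ are the products $x\cdot w$. Hence an element of rank $\ge3$ defines a nowhere vanishing section of $\Sym^2\cT$.

The partial derivatives of $F$ generate the maximal ideal at each node, and $\sum x_iF_i=0$ on $X$. So they define a surjection $\gamma\colon\cT\to\OO_Y(M)$. We also denote by $\gamma$ the corresponding {\em Gauss map} $Y\to\pp(W^*)$, whose image is the dual variety of $X$. In particular $M$ is nef and $\delta\ge0$. We define vector bundles of ranks $2$ and $5$ on $Y$ by
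$$\cK=\ker\bigl(\cT\to\OO_Y(M)\bigr),\qquad \cS=\ker\bigl(\Sym^2\cT\to\OO_Y(2M)\bigr).$$
Thus $\cS$ consists of the symmetric forms $g$ on $\cT^*$ such that $g(\gamma,\gamma)=0$. Multiplication gives a surjection $W\otimes\cK\to\cS$. Outside $E$ the bundle $\cK(H)$ is the tangent bundle of $Y$. The bundle $\cT^*(H)$ and its quotient $\cK^*(H)$ are globally generated, because $\Omega^1_{\pp^3}(2)$ is.

We have $\ch(\cK)=4-e^{-H}-e^M$ and $\ch(\cS)=10-4e^{-H}-e^{2M}$. Therefore
\begin{equation}\label{chern}
\begin{aligned}
c_1(\cK)&=H-M, &\qquad c_2(\cK^*(H))&=\delta+d,\\
c_1(\cS)&=4H-2M, & 2\ch_2(\cS)&=-4d-4\delta .
\end{aligned}
\end{equation}

\begin{lem}\label{onE}
The Gauss map embeds each $E_i\cong\pp^1$ as a smooth conic, and
$$\cK|_{E_i}\cong\OO(-1)^2,\qquad \cS|_{E_i}\cong\OO\oplus\OO(-1)^4 .$$
A nonzero section of $\cS|_{E_i}$ is everywhere a nondegenerate form.
\end{lem}
\begin{proof}
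Let $x$ be the node. On $E_i$ the bundle $\cT$ is trivial with fibre $W/x$, and $M$ has degree $2$. The map $W/x\to H^0(\OO_{\pp^1}(2))$ is given by the derivatives of the equation of the tangent cone, so it is an isomorphism. Hence $\gamma(E_i)$ is a smooth conic in $\pp((W/x)^*)$. The map $\Sym^2(W/x)\to H^0(\OO_{\pp^1}(4))$ is onto, and its kernel is spanned by the equation of this conic. Finally, the kernel of the evaluation map of $\OO_{\pp^1}(m)$ is $\OO(-1)^m$.
\end{proof}

The {\em slope} of a torsion free sheaf $\cV$ of rank $r$ on $Y$ is $c_1(\cV)\cdot H/(rd)$, so that $H$ has slope $1$. The sheaf is {\em strongly semistable} if $\Fr^{e*}\cV$ is slope semistable for every $e\ge0$. We use the following two results of Langer (\cite{La}, Theorems 2.7 and 3.2), for which the polarization need only be nef.
\begin{itemize}
\item[(a)] For $e\gg0$ the Harder--Narasimhan factors of $\Fr^{e*}\cV$ are strongly semistable.
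\item[(b)] If $\cV$ is strongly semistable, then $2r\ch_2(\cV)\le c_1(\cV)^2$.
\end{itemize}
Divide the slopes of the factors in (a) by $p^e$, and repeat each of them as many times as the rank of the factor. The resulting numbers $\mu_1\ge\ldots\ge\mu_r$ do not depend on $e$. We call them the {\em Frobenius slopes} of $\cV$. Their sum is $c_1(\cV)\cdot H/d$, and every nonzero torsion free quotient of $\cV$ has all its Frobenius slopes $\ge\mu_r$.

The term $ak/2$ in the next statement plays the role of the local terms in \cite{Mi}.

\begin{prop}\label{bog}
Let $\cV$ be a vector bundle of rank $r$ on $Y$ such that $\cV|_{E_i}\cong\OO^{r-a}\oplus\OO(-1)^a$ for every $i$. Then its Frobenius slopes satisfy
$$d\sum_j\mu_j^2\ \ge\ 2\ch_2(\cV)+\frac{ak}2 .$$
\end{prop}
\begin{proof}
Take $e$ as in (a), and put $s=p^e$ and $m=(s-1)/2$. Let $\cQ=\bigoplus_i\OO_{E_i}(-1)^a$, which is a quotient of $\cV$. The sheaf $\Fr^{e*}\cQ$ is locally free on the divisor $sE$. Let $\cQ'$ be its restriction to $mE$, and let $\cV'$ be the kernel of the surjection $\Fr^{e*}\cV\to\cQ'$.

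The sheaf $\cQ'$ has a filtration with quotients $\bigoplus_i\OO_{E_i}(2j-s)^a$ for $0\le j<m$. Since $\ch_2(\OO_{E_i}(t))=t+1$, we get $\ch_2(\cQ')=-akm(s-m)$. Hence
$$2\ch_2(\cV')=2s^2\ch_2(\cV)+\frac{ak}{2}(s^2-1).$$

The sheaves $\cV'$ and $\Fr^{e*}\cV$ agree outside $E$, and $H\cdot E_i=0$. So the Harder--Narasimhan factors of $\cV'$ are strongly semistable, with the same ranks and slopes as those of $\Fr^{e*}\cV$. We apply (b) and the inequality $c_1^2\le(c_1\cdot H)^2/d$ to each factor, and obtain $2\ch_2(\cV')\le s^2d\sum\mu_j^2$. Now divide by $s^2$ and let $e$ tend to infinity.
\end{proof}

\begin{lem}\label{lower}
If $\delta\le d(2d-3)$, then all the Frobenius slopes of $\cK$ and of $\cS$ are $\ge-d/2$, and those of $T_Y$ are $\ge 1-d/2$.
\end{lem}
\begin{proof}
It is enough to treat $\cK$. Its Frobenius slopes satisfy $\mu_1+\mu_2=2-d$, so we may assume $\mu_1>\mu_2$. For some $s=p^e$ there is a saturated line bundle $L\subset\Fr^{e*}\cK$ of slope $s\mu_1$. Put $B=sH-L$.

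The map $\Fr^{e*}(\cK^*(H))\to\OO_Y(B)$ is onto outside a finite set. Hence $B$ is nef, and $B\cdot E_i\ge s$ by Lemma \ref{onE}. We have $B\cdot H=sd(1-\mu_1)\ge0$, so (\ref{hodge}) gives
$$(1-\mu_1)^2\ge\frac k{2d}=\frac{(d-1)^2-\delta/d}{4}\ge\frac{(d-2)^2}4 .$$
Thus $\mu_1\le2-d/2$, that is, $\mu_2\ge-d/2$.
\end{proof}

\section{Surfaces of small class}\label{small}

We keep the notation of Section \ref{tools}, and in this section we assume that
\begin{equation}\label{hyp}
2\delta\le d(3d-23)\qquad\text{and}\qquad 45\,\delta<d(d^2+6d-207).
\end{equation}
Since $\delta\ge0$, the second inequality implies $d\ge12$. The first one is equivalent to $k\ge d(2d^2-7d+25)/4$. It implies that $k>d^3/18$ and that Lemma \ref{lower} applies.

\begin{prop}\label{form}
There exist a divisor $D$ on $Y$ with $D\cdot H<\frac16d^2-4d$ and a section $g$ of $\cS(D)$ with finitely many zeros.
\end{prop}
\begin{proof}
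Let $\mu_1\ge\ldots\ge\mu_5$ be the Frobenius slopes of $\cS$. By (\ref{chern}), Lemma \ref{onE} and Proposition \ref{bog},
$$\sum\mu_j=6-2d,\qquad \sum\mu_j^2\ge\frac{2k-4d-4\delta}{d}=(d-1)^2-4-\frac{5\delta}d .$$
The numbers $\nu_j=\mu_j+d/2$ are non-negative by Lemma \ref{lower}, and their sum is $\nu=d/2+6$. The inequality above becomes
$$\nu^2-\sum\nu_j^2\le2d+39+\frac{5\delta}d .$$
By (\ref{hyp}) the right hand side is less than $(d+12)^2/9=\frac49\nu^2$. So $\sum\nu_j^2>\frac59\nu^2$.

Since $\sum\nu_j^2\le\nu_1\nu$, we have $\nu_1>\nu/2$. Then $\sum\nu_j^2\le\nu_1^2+(\nu-\nu_1)^2$ gives $\nu_1>\frac23\nu$, and hence $\nu_2<\frac13\nu$. In other words
\begin{equation}\label{gap}
\mu_1>4-\frac d6,\qquad \mu_1-\mu_2>\frac d6+2 .
\end{equation}

In particular, for $e\gg0$ the first step of the Harder--Narasimhan filtration of $\Fr^{e*}\cS$ is a line bundle. We show that it descends to $\cS$, by the usual argument with the canonical connection (cf. \cite{SB}, \cite{La}). Let $e\ge0$ be the least integer such that $\Fr^{e*}\cS$ contains a saturated line bundle $L$ of slope $\ge p^e\mu_1$. A high Frobenius pull-back of $L$ is the first step of the Harder--Narasimhan filtration. So every nonzero subsheaf of $\Fr^{e*}\cS/L$ has slope $\le p^e\mu_2$.

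Suppose that $e>0$. The canonical connection on $\Fr^{e*}\cS$ induces an $\OO_Y$-linear map $L\otimes T_Y\to\Fr^{e*}\cS/L$. If this map is nonzero, then its image has slope $\ge p^e\mu_1+1-d/2$ by Lemma \ref{lower}. This gives $p^e(\mu_1-\mu_2)\le d/2-1$, which contradicts (\ref{gap}) because $p\ge3$. So $L$ is preserved by the connection. By Cartier descent (\cite{Ka}, Theorem 5.1) it is the pull-back of a subsheaf of $\Fr^{(e-1)*}\cS$, against the choice of $e$. Hence $e=0$, and we take $D=-L$.
\end{proof}

We fix $D$ and $g$, and we regard $g$ as a symmetric form on $\cT^*$ with values in $\OO_Y(D)$. Put
$$B=D+2H,\qquad b=B\cdot H,\qquad m_i=B\cdot E_i .$$
For $\omega\in H^0(\cT^*(H))$ we have $g(\omega,\omega)\in H^0(B)$. The only common zeros of these sections are the zeros of $g$. So $B$ is nef, $m_i\ge0$ and $0\le b<d^2/6$.

\begin{lem}\label{nondeg}
The section $\det g\in H^0(2H+3D)$ is not zero.
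\end{lem}
\begin{proof}
By (\ref{hodge}) we have $\sum m_i^2\le2b^2/d<d^3/18<k$. So $D\cdot E_i=m_i=0$ for some $i$. The restriction of $g$ to this curve is a nonzero section of $\cS|_{E_i}$, and Lemma \ref{onE} applies.
\end{proof}

The next lemma lowers the bound on $b$ from quadratic to linear in $d$.

\begin{lem}\label{count}
One has $b<3(d-3)$.
\end{lem}
\begin{proof}
Let $\Delta$ be the divisor of $\det g$; its class is $3B-4H$. Choose a general $\omega\in H^0(\cT^*(H))$, and let $\Gamma$ be the zero scheme of its image in $\cK^*(H)$. The bundle $\cT^*(H)$ is globally generated, and $g$ is generically nondegenerate with finitely many zeros. So the following hold:
\begin{itemize}
\item $\Gamma$ is finite and disjoint from $\Delta$, and it has length $\delta+d$ by (\ref{chern});
\item $g(\omega,\omega)$ defines a divisor $B_\omega\in|B|$ having no component in common with $\Delta$;
\item $g(\omega,\gamma)$ defines a divisor $P_\omega\in|M-H+B|$.
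\end{itemize}
We bound the local intersection number of $B_\omega$ and $P_\omega$ at a point $y\in Y$.

Suppose that $y\notin\Gamma$. Then $\gamma,\omega$ are part of a local basis of $\cT^*$. Since $g(\gamma,\gamma)=0$, the determinant of $g$ in this basis lies in the ideal generated by $g(\omega,\gamma)$ and $g(\omega,\omega)$. Hence $(B_\omega\cdot P_\omega)_y\le(B_\omega\cdot\Delta)_y$.

Suppose that $y\in\Gamma$. Then $g$ is nondegenerate at $y$. So there is a local basis $\gamma,e_1,e_2$ with $g(\gamma,e_1)=1$ and $g(\gamma,e_2)=0$, and $g(e_2,e_2)$ is a unit. Write $\omega=w_0\gamma+w_1e_1+w_2e_2$. The ideal of $\Gamma$ is $(w_1,w_2)$, and the ideal of $B_\omega\cap P_\omega$ is $(w_1,w_2^2)$. Hence $(B_\omega\cdot P_\omega)_y$ is twice the length of $\Gamma$ at $y$.

Summing over $y$, we obtain
$$B\cdot(M-H+B)\le B\cdot(3B-4H)+2(\delta+d).$$
We substitute $B\cdot M=(d-1)b-\sum m_i$ and use (\ref{hodge}):
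\begin{align*}
2(\delta+d)&\ge(d+2)b-\sum m_i-2B^2\\
&\ge(d+2)b-\frac{2b^2}d+\sum(m_i^2-m_i)\ \ge\ (d+2)b-\frac{2b^2}d .
\end{align*}
The last expression is increasing in $b$ for $b\le d^2/6$. So $b\ge3(d-3)$ would give
$$2\delta\ge3(d+2)(d-3)-18(d-3)-2d=3d^2-23d+36,$$
which contradicts (\ref{hyp}).
\end{proof}

The following fact on plane curves is known. We prove it with Lazarsfeld's vector bundle method \cite{Lz2}, to make clear that it holds in characteristic $p$.

\begin{lem}\label{plane}
Let $C\subset\pp^2$ be a smooth curve of degree $d\ge3$, and let $A$ be a globally generated line bundle on $C$ of degree $a<3(d-3)$. Then $H^0(A^{-1}(2))\ne0$.
\end{lem}
\begin{proof}
Choose two sections $s_1,s_2$ that generate $A$, and let $\cF$ be the kernel of the resulting map $\OO_{\pp^2}^2\to A$. It is a vector bundle with $c_1=-d$ and $c_2=a$. We have $c_1^2-4c_2>d^2-12(d-3)\ge0$. A stable bundle of rank $2$ on $\pp^2$ satisfies $4+c_1^2-4c_2=\chi(\mathcal{E}nd)\le1$, so $\cF$ is not stable.

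Hence the least $t$ with $H^0(\cF(t))\ne0$ satisfies $t\le d/2$. A nonzero section of $\cF(t)$ has finitely many zeros, so $0\le c_2(\cF(t))=a-t(d-t)$. It follows that $t\le2$. Thus there are quadratic forms $P_1,P_2$, not both zero, with $P_1s_1+P_2s_2=0$ on $C$. Then $(P_1,P_2)=h\,(s_2,-s_1)$ on $C$ for a nonzero section $h$ of $A^{-1}(2)$.
\end{proof}

\begin{thm}\label{dual}
If a nodal surface satisfies {\rm(\ref{hyp})}, then its dual variety lies on a quadric of rank $3$ or $4$.
\end{thm}
\begin{proof}
Let $\Pi$ be a general plane. The curve $C=X\cap\Pi$ is smooth and contains no node, so we regard it as a curve on $Y$. It contains no zero of $g$, and $g$ is nondegenerate at its general point. In particular $B|_C$ is globally generated. By Lemmas \ref{count} and \ref{plane} there is a nonzero $h\in H^0(\OO_C(-D))$. So $hg$ is a section of $\Sym^2\cT$ over $C$.

We claim that $\Sym^2W\to H^0(C,\Sym^2\cT)$ is onto. By (\ref{euler}) we have $H^0(\Pi,\Sym^2\cT)=\Sym^2W$, and $H^1(\Pi,(\Sym^2\cT)(t))=0$ for $t\ge-1$. On $\Pi$ we have $\cT=\OO\oplus\cT'$, where $\cT'=T_\Pi(-1)$ has dual $\cT'(-1)$. So $\Sym^2\cT$ is the direct sum of the bundles $\Sym^j\cT'$, $j=0,1,2$. By Serre duality $H^1((\Sym^j\cT')(-d))$ is dual to $H^1((\Sym^j\cT')(d-3-j))$, which is zero. Hence $H^1(\Pi,(\Sym^2\cT)(-d))=0$, and the claim follows.

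Thus $hg$ comes from an element $Q_\Pi\in\Sym^2W$. It vanishes on $\gamma(C)$. It has rank $\ge3$, since its image in $\Sym^2(W/x)$ is nondegenerate for general $x\in C$.

Now fix $\Pi$, let $\Pi'$ be another general plane and put $\ell=\Pi\cap\Pi'$. As sections of $\Sym^2\cT$, both $Q_\Pi$ and $Q_{\Pi'}$ are proportional to $g$ at the $d$ distinct points of $\ell\cap X$. So $Q_\Pi\wedge Q_{\Pi'}$ vanishes at these points. Since $\cT|_\ell=\OO(1)\oplus\OO^2$, the bundle $\wedge^2\Sym^2\cT|_\ell$ is a sum of line bundles of degree $\le3<d$. Therefore $Q_\Pi\wedge Q_{\Pi'}$ vanishes on $\ell$.

The two sections vanish nowhere, so on $\ell$ they differ by a constant factor. By (\ref{euler}) the map $\Sym^2W\to H^0(\ell,\Sym^2\cT)$ is injective, so $Q_{\Pi'}$ is a scalar multiple of $Q_\Pi$. Hence $Q_\Pi$ vanishes on the Gauss image of a general plane section, and therefore on $\gamma(Y)$.
\end{proof}

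\section{Nodal surfaces whose dual lies on a quadric}\label{quadric}

In this section we drop the assumption (\ref{hyp}). We first check that the surfaces (\ref{Xq}) have the stated properties.

\begin{ex}\label{example}
Let $q$ be a power of $p$. Let $\langle\ ,\ \rangle$ be a nondegenerate symmetric form on $\bbF_q^4$, put $N(x)=\langle x,x\rangle$, and let
\begin{equation}\label{DL}
F=\langle x^{(q)},x\rangle-N(x)^{\frac{q+1}2}.
\end{equation}
There are two such forms up to isometry, according as the discriminant is a square or not. They give the surfaces $X_q^+$ and $X_q^-$.

The gradient of $F$ with respect to $\langle\ ,\ \rangle$ is $x^{(q)}-N(x)^{\frac{q-1}2}x$. Since $\deg F\equiv1 \pmod p$, its zeros are exactly the singular points. At such a point $N(x)\ne0$, and if we scale $x$ so that $N(x)=1$ the condition becomes $x\in\bbF_q^4$. The derivative of the gradient at $x$ is $v\mapsto-v+\langle x,v\rangle x$. It has rank $3$, so the point is a node.

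The equation $N(x)=1$ has $q^3-q$ solutions in $\bbF_q^4$ if the discriminant is a square, and $q^3+q$ otherwise (\cite{LN}, Theorem 6.26). So $X_q^\pm$ is nodal with $(q^3\mp q)/2$ nodes. In terms of $d=q+1$, the class of $X_q^+$ is $d(d-1)$ and the class of $X_q^-$ is $(d-1)(d-2)$.
\end{ex}

\begin{remark}
The points of the quadric threefold $w^2=N(x)$ that are orthogonal to their Frobenius image form a well-known nodal model of a Deligne--Lusztig surface of type $B_2$; see \cite{DL}, \cite{Ro}, \cite{GS}. The surface (\ref{DL}) is its quotient by $w\mapsto-w$.
\end{remark}

The Frobenius map will be recognized by means of the next proposition. Over $\bbC$ the corresponding statements are due to Lazarsfeld \cite{Lz1} and to Paranjape and Srinivas \cite{PS}. Here we have to allow inseparable maps.

\begin{prop}\label{maps}
Let $Z\subset\pp^4$ be a smooth quadric, given by an equation over $\bbF_p$. Then:
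\begin{itemize}
\item[(i)] there is no finite morphism $\pp^3\to Z$;
\item[(ii)] every finite morphism $Z\to Z$ is the map $z\mapsto z^{(p^e)}$, for some $e\ge0$, followed by a linear automorphism of $Z$.
\end{itemize}
\end{prop}
\begin{proof}
Let $V$ be $\pp^3$ or $Z$, and let $\tau\colon V\to Z$ be finite. If $d\tau=0$, then $\tau$ factors through the map $x\mapsto x^{(p)}$ of $V$ to itself. So we may assume $d\tau\ne0$, and we must show that $V=Z$ and that $\tau$ is a linear automorphism.

Write $\pp^4=\pp(U)$. The bundle $\Omega^1_Z$ is the subbundle of $\wedge^2U\otimes\OO_Z$ with fibre $y\wedge y^\perp$ at $y$. The Pl\"ucker vector $\theta_\ell$ of a line $\ell\subset Z$ is therefore a section of $\Omega^1_Z|_\ell$. As $\ell$ varies among the lines through $y$, the vectors $\theta_\ell$ describe a smooth conic in the projectivized cotangent space at $y$.

Let $x\in V$ be a point with $d\tau_x\ne0$, and put $y=\tau(x)$. For all but at most two of the lines $\ell$ through $y$, the covector $\tau^*\theta_\ell$ is nonzero at $x$. For such a line choose an irreducible curve $R\subset\tau^{-1}(\ell)$ through $x$. Then $\tau^*\theta_\ell$ is a nonzero section of $\Omega^1_V|_R$. This is impossible for $V=\pp^3$, since $\Omega^1_{\pp^3}$ is a subbundle of $\OO(-1)^4$.

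So $V=Z$, and the section is a constant bivector which lies in $x'\wedge x'^\perp$ for all $x'\in R$. Hence $R$ is a line and $\tau^*\theta_\ell$ is a multiple of $\theta_R$. Since $\tau(R)=\ell$, we obtain in this way infinitely many lines $R$ through $x$. This has two consequences. First, the image of the transpose of $d\tau_x$ contains infinitely many points of a smooth conic. So $d\tau_x$ is an isomorphism and $\tau$ is separable. Second, $\tau$ maps the cone $Z\cap x^\perp$ into $Z\cap y^\perp$.

Write $\tau^*\OO(1)=\OO(m)$. A general $y$ has $m^3$ preimages, and $d\tau\ne0$ at each of them. So the divisor $\tau^*(Z\cap y^\perp)\in|\OO(m)|$ contains $m^3$ distinct hyperplane sections. Hence $m=1$.
\end{proof}

For the rest of the section $X=\{F=0\}$ is a nodal surface of degree $d\ge3$ with at least one node, whose dual variety lies on a quadric $Q$ of rank $3$ or $4$. In suitable coordinates this means that
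\begin{equation}\label{pde}
\sum_{i\in I}F_i^2=-2FG
\end{equation}
for a form $G$ of degree $d-2$. Here $I=\{1,2,3\}$ in rank $3$ and $I=\{0,1,2,3\}$ in rank $4$. Put $N=\sum_{i\in I}x_i^2$. Let $\Si$ be the plane $x_0=0$ in rank $3$, and the quadric $N=0$ in rank $4$. Then $\Si$ is the set of points $x$ such that the image of $Q$ in $\Sym^2(W/x)$ is degenerate. By Lemma \ref{onE}, no node lies on $\Si$. So
\begin{equation}\label{onSigma}
M\cdot R=(d-1)H\cdot R\quad\text{for every curve } R\subset X\cap\Si .
\end{equation}

\begin{lem}\label{noforms}
{\rm(i)} The curve $X\cap\Si$ is reduced.

{\rm(ii)} A form of degree $\le d-2$ that vanishes at all the nodes of $X$ is zero.
\end{lem}
\begin{proof}
(i) Along a multiple component $R$ the surfaces $X$ and $\Si$ would have the same tangent planes. The Gauss map of $\Si$ is constant or linear, so $M\cdot R\le H\cdot R$. This contradicts (\ref{onSigma}).

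(ii) Suppose that there is a nonzero $P\in H^0(M-H)$. We find in $X\cap\Si$ a curve of degree $d$ that is supported on at most two lines. This contradicts (i).

Assume that the rank is $4$. Identify $W$ with the space of $2\times2$ matrices, in such a way that $\Si=\{\det x=0\}$ and $Q$ consists of the linear forms $x\mapsto\alpha^tx\beta$. Then $\gamma$ is given by two morphisms $\alpha,\beta\colon Y\to\pp^1$, and $M=A_1+A_2$, where $A_1=\alpha^*\OO(1)$ and $A_2=\beta^*\OO(1)$. By Lemma \ref{onE} we have $A_j\cdot E_i=1$. So $(d-1)A_j\cdot H=A_1\cdot A_2+k$ does not depend on $j$.

Every point lies on its tangent plane, so $\alpha^tx\beta=0$ on $Y$. Hence $\alpha^tx=s\,(\beta_2,-\beta_1)$ for a section $s$ of $H+A_1-A_2$, and $s$ divides $\det x$. Thus the divisor $C$ of $s$ is a curve of degree $d$ contained in $X\cap\Si$. Since $E_i$ is a section of $\alpha$, we have $\alpha_*\OO_Y=\OO_{\pp^1}$. So the divisor of $sP\in H^0(2A_1)$ is the sum of two fibres of $\alpha$, and $\alpha$ takes at most two values on $C$. On $C$ we have $\alpha^tx=0$, and for fixed $\alpha$ this is the equation of a line.

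Assume that the rank is $3$. Consider $F_0,\ldots,F_3$ as sections of $M$. At a common zero of $F_1,F_2,F_3$ the tangent plane is $\Si$, so by (\ref{onSigma}) there are finitely many such points. Outside them $(F_1:F_2:F_3)$ maps $Y$ to a smooth conic. Hence $M=2A$, and there are $a_0,a_1\in H^0(A)$ such that $F_1,F_2,F_3$ span the same space as $a_0^2,a_0a_1,a_1^2$.

At a common zero of $a_0,a_1$ the section $F_0$ does not vanish. So the relation $x_0F_0=-\sum_{i\in I}x_iF_i$ shows that $x_0$ lies in the ideal sheaf $(a_0,a_1)^2$. Let $\varphi\colon Y'\to\pp^1$ be a resolution of the pencil $(a_0:a_1)$. Then $x_0P$ defines a section of $\varphi^*\OO(2)$. The curve $E_i$ is a section of $\varphi$, so $x_0P$ is a quadratic form in $a_0,a_1$. Hence $(F_1:F_2:F_3)$ takes at most two values on $X\cap\Si$. On this curve $\sum_{i\in I}x_iF_i=0$, so it is supported on at most two lines.
\end{proof}

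Next we look at the equation (\ref{pde}) near a node.

\begin{lem}\label{local}
Let $\mm$ be the maximal ideal of $\kk[[y_1,y_2,y_3]]$. Let $f\in\mm^2$ have nondegenerate quadratic part, and suppose that $\sum(\partial_if)^2\equiv-2fu \pmod{\mm^4}$ for some power series $u$. Then $c=u(0)$ is nonzero, and there is a linear form $l$ such that
$$f\equiv-\frac c2(1+l)\sum y_i^2\pmod{\mm^4},\qquad u\equiv c(1+2l)\pmod{\mm^2}.$$
Moreover $\sum\partial_i^2f+3u\equiv cl\pmod{\mm^2}$.
\end{lem}
\begin{proof}
Let $f^{(j)}$ and $u^{(j)}$ be the homogeneous parts of degree $j$, and let $A$ be the Hessian matrix of $f^{(2)}$. In degree $2$ the congruence says that $A^2=-cA$. So $c\ne0$ and $f^{(2)}=-\frac c2\sum y_i^2$. In degree $3$ it says that $-6cf^{(3)}=-2cf^{(3)}-2u^{(1)}f^{(2)}$. So $f^{(3)}=lf^{(2)}$ with $l=u^{(1)}/2c$. Finally $\sum\partial_i^2f\equiv-c(3+5l)\pmod{\mm^2}$.
\end{proof}

\begin{thm}\label{class}
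Let $X\subset\pp^3$ be a nodal surface of degree $d\ge3$ with at least one node, and assume that its dual variety lies on a quadric of rank $3$ or $4$. Then $q=d-1$ is a power of $p$, and $X$ is projectively equivalent to $X_q^+$ or to $X_q^-$.
\end{thm}
\begin{proof}
For $i\in I$ put $\sigma_i=F_i+Gx_i$. We write $\delta_{ij}$ for the Kronecker symbol.

\smallskip
{\em Step 1: the rank is not $3$.} Suppose that it is. The nodes lie in the chart $x_0=1$, and Lemma \ref{local} applies to $F$ and $G$ at each of them. So at the nodes $G\ne0$ and $F_{ij}+G\delta_{ij}=0$ for $i,j\in I$. By Lemma \ref{noforms}\,(ii), $F_{ij}=-G\delta_{ij}$ identically. Taking $i\ne j$ we get $G_j=-\partial_iF_{ij}=0$ for $j\in I$. Define a form $\rho$ by
$$F=\rho+\sum_{i\in I}\sigma_ix_i-\frac12GN .$$
Then $G$, $\sigma_i$ and $\rho$ are killed by $\partial_1,\partial_2,\partial_3$, and (\ref{pde}) becomes
\begin{equation}\label{null}
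\sigma_1^2+\sigma_2^2+\sigma_3^2+2G\rho=0 .
\end{equation}

A form of degree $n$ killed by $\partial_1,\partial_2,\partial_3$ is $x_0^r$ times a $p$-th power, where $0\le r<p$ and $r\equiv n\pmod p$. The degrees of $G$, $\sigma_i$, $\rho$ are $d-2$, $d-1$, $d$, and at most one of these is divisible by $p$. If $p\nmid d-1$, then $F|_\Si$ is zero or has a multiple factor, against Lemma \ref{noforms}\,(i). So $p\mid d-1$. Then the $\sigma_i$ and $\rho'=\rho/x_0$ are $p$-th powers, and $x_0^2$ divides $G$.

Suppose that the five forms $x_0G,\sigma_1,\sigma_2,\sigma_3,\rho'$ of degree $d-1$ have a common zero. At this point $G$, $F$, $F_1$, $F_2$, $F_3$ vanish. So does $F_0$: this follows from Euler's formula if $x_0\ne0$, and from $F_0=\rho'-\frac12G_0N$ if $x_0=0$. We get a node at which $G=0$, which is impossible. So by (\ref{null}) the five forms define a finite morphism from $\pp^3$ to a smooth quadric threefold. This contradicts Proposition \ref{maps}\,(i).

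\smallskip
{\em Step 2: relations at the nodes in rank $4$.} The equation (\ref{pde}) is invariant under the orthogonal group of $N$, and this group can move any node to $(1,0,0,0)$. For a node at this point, Euler's formula shows that $F_0(1,y)$ and $F_{00}(1,y)$ lie in $\mm^2$. So Lemma \ref{local} applies to $f=F(1,y)$ and $u=G(1,y)$. It shows that at every node
\begin{equation}\label{hess}
G\ne0,\qquad F_{ij}+G\delta_{ij}=\frac GN\,x_ix_j .
\end{equation}

In particular the form $\sum_iF_{ii}+3G$ vanishes at the nodes. By Lemma \ref{noforms}\,(ii) it is zero. Hence $l=0$ in Lemma \ref{local}, at every node: $f$ has no cubic term and $u$ has no linear term. The second property says that the gradient of $G$ is proportional to $x$ at the nodes. So the forms $x_iG_j-x_jG_i$, which have degree $d-2$, are zero. Therefore there is a form $h$ with
\begin{equation}\label{gradG}
G_i=hx_i,\qquad (d-2)G=hN .
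\end{equation}

\smallskip
{\em Step 3: $p$ does not divide $d-2$.} Suppose that it does. Then $G_i=0$ for all $i$ by (\ref{gradG}). At a node $(1,0,0,0)$ we have $F_{0ij}=(d-2)F_{ij}=0$, and the other third derivatives of $F$ vanish because $f$ has no cubic term. So the third derivatives vanish at all the nodes, and hence identically.

Differentiating (\ref{pde}) twice, we find that the matrix $J=(F_{ij}+G\delta_{ij})$ satisfies $J^2=GJ$. The idempotent matrix $J/G$ has constant rank on the set $G\ne0$, and this rank is $1$ by (\ref{hess}). So $J=(v_iw_j)$ for suitable forms $v_i,w_j$. Since $d-1=1$ in $\kk$, we get
$$F_i=\sum_jF_{ij}x_j=v_i\sum_jw_jx_j-Gx_i .$$
As $p\nmid d$, the surface $X$ is singular wherever $G=\sum w_jx_j=0$. This set has positive dimension, a contradiction.

\smallskip
{\em Step 4: the equation of $X$.} By Step 3 and (\ref{gradG}), $N$ divides $G$. So the second relation in (\ref{hess}) is a relation between forms of degree $d-2$, and it holds identically. Multiplying it by $x_j$ and summing over $j$ gives $(d-1)F_i=0$. Hence $d=1$ in $\kk$. Write $\sigma=(\sigma_0,\ldots,\sigma_3)$. Euler's formula and (\ref{pde}) now give
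\begin{equation}\label{sigma}
F=\sum_i\sigma_ix_i-GN,\qquad N(\sigma)=G^2N .
\end{equation}

Let $Z\subset\pp^4$ be the quadric $w^2=N(x)$, and consider
$$\tau(x,w)=\bigl(\sigma(x),\,G(x)w\bigr).$$
By (\ref{sigma}) this maps $Z$ to itself. At a base point we would have $G=0$, because $N$ divides $G$, and then all the $F_i$ would vanish. This is excluded by (\ref{hess}). So $\tau$ is a finite morphism, given by forms of degree $d-1$.

By Proposition \ref{maps}\,(ii), $q=d-1$ is a power of $p$, and the components of $\tau$ are linear combinations of $x_0^q,\ldots,x_3^q$ and $w^q=N^{\frac{q-1}2}w$. Comparing the even and odd parts in $w$, we get $\sigma(x)=Ax^{(q)}$ for a constant matrix $A$, and $G=cN^{\frac{q-1}2}$ with $c\ne0$. Dividing $F$ by $c$ divides $G$ and $\sigma$ by $c$, so we may assume $c=1$. Then $N(\sigma(x))=N(x)^q$. In particular $A$ is invertible.

So $\sigma$ is a bijective $q$-semilinear map of $W$. By Lang's theorem \cite{Lg}, $W$ has a basis consisting of fixed vectors of $\sigma$. In this basis $\sigma(x)=x^{(q)}$, and the identity $N(x^{(q)})=N(x)^q$ says that $N$ has coefficients in $\bbF_q$. By (\ref{sigma}), $F$ is the form (\ref{DL}).
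\end{proof}

\section{An application}\label{appl}

We apply the previous results to the maximal number $\mu_p(d)$ of nodes of a nodal surface of degree $d$ in $\pp^3$ over $\kk$.

\begin{thm}\label{max}
Let $X\subset\pp^3$ be a nodal surface of degree $d$ with $k$ nodes, over an algebraically closed field of characteristic $p>2$.
\begin{itemize}
\item[(i)] If $d\ge41$, then $2k\le(d-1)^3+(d-1)$. Equality holds if and only if $q=d-1$ is a power of $p$ and $X$ is projectively equivalent to $X_q^-$. In particular
$$\mu_p(q+1)=\frac{q^3+q}2\quad\text{for every power $q\ge41$ of $p$.}$$
\item[(ii)] If $d\ge56$, then $4k\ge d(2d^2-7d+25)$ if and only if $q=d-1$ is a power of $p$ and $X$ is projectively equivalent to $X_q^+$ or to $X_q^-$.
\end{itemize}
\end{thm}
\begin{proof}
By Theorems \ref{dual} and \ref{class}, a nodal surface that satisfies (\ref{hyp}) is one of the $X_q^\pm$.

(i) The inequality to be proved is $\delta\ge(d-1)(d-2)$. Suppose that $\delta\le(d-1)(d-2)$. The two conditions (\ref{hyp}) then follow from
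$$d^2-17d-4\ge0\qquad\text{and}\qquad d^3-39d^2-72d-90>0,$$
both of which hold for $d\ge41$. So $X$ is $X_q^+$ or $X_q^-$. By Example \ref{example} the first has class $d(d-1)$ and the second has class $(d-1)(d-2)$. This proves (i).

(ii) The condition on $k$ is the first inequality in (\ref{hyp}). It implies the second one when $2d^2-123d+621>0$, and this holds for $d\ge56$. Conversely, the surfaces $X_q^\pm$ have $2\delta\le2d(d-1)\le d(3d-23)$.
\end{proof}

\begin{remark}
By (ii), the numbers of nodes that occur in degree $d=q+1\ge56$ are far from forming an interval. The two largest are $(q^3+q)/2$ and $(q^3-q)/2$, and the next one is smaller than these by more than $d(d-21)/4$.
\end{remark}

\begin{remark}
Some lower bound on $d$ is needed in (i), since a Kummer quartic has $16$ nodes while $X_3^-$ has $15$. The sextic $X_5^-$ has $65$ nodes, which is the maximum over $\bbC$. The octic $X_7^-$ has $175$ nodes, one more than Miyaoka's bound. We do not know whether (i) holds for $6\le d\le40$. When $d-1$ is not a power of $p$ our result is only an upper bound, and it gives nothing new in characteristic zero.
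\end{remark}

\begin{thebibliography}{DMP}

\bibitem[Ba]{Ba} W. Barth, {\em Two projective surfaces with many nodes, admitting the symmetries of the icosahedron}, J. Algebraic Geom. {\bf 5} (1996), 173--186.

\bibitem[Be]{Be} A. Beauville, {\em Sur le nombre maximum de points doubles d'une surface dans $\pp^3$ $(\mu(5)=31)$}, Journ\'ees de G\'eom\'etrie Alg\'ebrique d'Angers 1979, Sijthoff \& Noordhoff, 1980, 207--215.

\bibitem[Ca]{Ca} F. Catanese, {\em Singularities of normal quartic surfaces I (char=2)}, arXiv:2106.09988.

\bibitem[CS]{CS} F. Catanese, M. Sch\"utt, {\em Singularities of normal quartic surfaces II (char=2)}, arXiv:2110.03078.

\bibitem[Ch]{Ch} S. V. Chmutov, {\em Examples of projective surfaces with many singularities}, J. Algebraic Geom. {\bf 1} (1992), 191--196.

\bibitem[DL]{DL} P. Deligne, G. Lusztig, {\em Representations of reductive groups over finite fields}, Ann. of Math. {\bf 103} (1976), 103--161.

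\bibitem[DMP]{DMP} I. Dolgachev, M. Mendes Lopes, R. Pardini, {\em Rational surfaces with many nodes}, Compositio Math. {\bf 132} (2002), 349--363.

\bibitem[GS]{GS} U. G\"ortz, S. Schr\"oer, {\em Deligne--Lusztig varieties whose canonical divisors have negativity}, arXiv:2605.02522.

\bibitem[JR]{JR} D. B. Jaffe, D. Ruberman, {\em A sextic surface cannot have $66$ nodes}, J. Algebraic Geom. {\bf 6} (1997), 151--168.

\bibitem[Ka]{Ka} N. M. Katz, {\em Nilpotent connections and the monodromy theorem: applications of a result of Turrittin}, Publ. Math. IH\'ES {\bf 39} (1970), 175--232.

\bibitem[Ke]{Ke} J. Keum, {\em Projective surfaces with many nodes}, arXiv:0908.4372.

\bibitem[Lg]{Lg} S. Lang, {\em Algebraic groups over finite fields}, Amer. J. Math. {\bf 78} (1956), 555--563.

\bibitem[La]{La} A. Langer, {\em Semistable sheaves in positive characteristic}, Ann. of Math. {\bf 159} (2004), 251--276.

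\bibitem[Lz1]{Lz1} R. Lazarsfeld, {\em Some applications of the theory of positive vector bundles}, Complete intersections (Acireale, 1983), Lecture Notes in Math. {\bf 1092}, Springer, 1984, 29--61.

\bibitem[Lz2]{Lz2} R. Lazarsfeld, {\em Lectures on linear series}, Complex algebraic geometry (Park City, 1993), Amer. Math. Soc., 1997, 161--219.

\bibitem[LN]{LN} R. Lidl, H. Niederreiter, {\em Finite fields}, second edition, Cambridge University Press, 1997.

\bibitem[Mi]{Mi} Y. Miyaoka, {\em The maximal number of quotient singularities on surfaces with given numerical invariants}, Math. Ann. {\bf 268} (1984), 159--171.

\bibitem[PS]{PS} K. H. Paranjape, V. Srinivas, {\em Self maps of homogeneous spaces}, Invent. Math. {\bf 98} (1989), 425--444.

\bibitem[Ro]{Ro} F. Rodier, {\em Nombre de points des surfaces de Deligne et Lusztig}, J. Algebra {\bf 227} (2000), 706--766.

\bibitem[SB]{SB} N. I. Shepherd-Barron, {\em Semi-stability and reduction mod $p$}, Topology {\bf 37} (1998), 659--664.

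\end{thebibliography}

\end{document}
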